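# Statistical phase of vortices in gapped quantum Hall ground states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fractional statistics is usually derived from the plasma analogy, which requires an explicit wave function. We prove that a spectral gap can take its place. We consider bosons or fermions in the lowest Landau level of a sphere, with finitely many repulsive pseudopotentials and a unique gapped ground state at filling $\nu$. The norm of the state with two Laughlin quasiholes, or with two Laughlin quasiparticles, obeys the plasma formula with a universal prefactor. The error decays as a power of the separation, uniformly in the particle number. Consequently the statistical phase, averaged over a window of separations, tends to $\pi\nu$. Together with the known gap of the $V_1$ interaction, this gives unconditional results for the $\nu=2/3$ state and for Laughlin's quasielectrons at $\nu=1/3$, whose statistics has long been in doubt.

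## I. Introduction

The most direct test for anyons in a quantum Hall liquid is to pierce it with two vortices and move one around the other. For the Laughlin state [1], the resulting Berry phase was obtained by Arovas, Schrieffer and Wilczek [2], assuming that the associated plasma screens. Graß, Juliá-Díaz and Lewenstein [3] applied the same vortex operator to numerically exact ground states of up to seven bosons. They found charges, and in the best cases statistical angles, close to the values set by the filling factor. For six bosons, the Laughlin values survived a $d$-wave repulsion up to $V_2/V_0\approx0.4$. The perturbed ground state has no plasma analogy, so the argument of Ref. [2] does not explain this robustness or show that it persists in large systems.

The closest rigorous results concern other states or other excitations. Lambert, Lundholm and Rougerie [4] controlled the quasihole Berry connection of a filled Landau level, using its determinantal structure. For gapped lattice systems, Kapustin and Sopenko [5] proved that the Hall conductance fixes the statistics of flux insertions (see also Ref. [6]). Those insertions are built from the Hamiltonian, and are not Laughlin's explicit, nonunitary operators. Fractional charge transport has been established for the Laughlin state on a thin cylinder [7].

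For Laughlin's quasiparticle operator even the expected answer is unsettled. Kjønsberg and Myrheim [8] found no well-defined statistics for up to 200 electrons. Whether the anyonic value appears at larger separations was left open in Ref. [9], and recent papers take a negative view [10, 11].

In this paper we determine the window-averaged statistical phase of both excitations for every gapped ground state of a finite-range repulsive pseudopotential Hamiltonian. The state need not be a zero mode or be close to a trial function. The only spectral input is the gap, which is now a theorem for the fermionic $V_1$ interaction [12–14].

The proof builds on three known ideas. The interaction conserves the guiding-center dipole moment, so it responds only to second derivatives of a potential [15]. A gap inequality implies exponential moment bounds [16]. Slowly varying operators have a symbol calculus [17]. We derive all the estimates that we need.

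## II. The system

We consider $N$ bosons or fermions in the lowest Landau level (LLL) of a sphere with $Q$ flux quanta [18]. The orbital space $\mathfrak h$ consists of the homogeneous polynomials of degree $Q$ in a spinor $(\zeta_1,\zeta_2)$. The particles may carry $\kappa$ internal states, on which none of our operators acts. The Hamiltonian is

$$H=\sum_{i<j}V_{ij},\qquad V=\sum_{l=0}^{l_*}V_lP_l,\qquad V_l\ge0, \tag{1}$$

where $P_l$ projects onto pair angular momentum $Q-l$. For bosons we require $V_0>0$. The filling is $\nu=N/(Q+1)$.

Our hypothesis is that the normalized ground state $\psi$, of energy $E$, is unique and gapped:

$$H\ge E+\Delta\,(1-|\psi\rangle\langle\psi|). \tag{G}$$

Then $\psi$ is rotation invariant, and each orbital has mean occupation $\nu$. Brackets $\langle\cdot\rangle$ denote expectations in $\psi$.

Positive constants $C,c$ may change from line to line. They depend only on $\kappa$, $l_*$, $\Delta$, upper bounds on the $V_l$, an upper bound $\nu_*$ on $\nu$, and, for bosons, a lower bound on $V_0$. They never depend on $N$ or $Q$. For fermions we assume $\nu_*<\kappa$.

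We give the sphere the radius $\sqrt Q/2$, so the unit of length is $\sqrt2$ magnetic lengths. Points at angle $\theta$ have Euclidean distance $|z-z'|=\sqrt Q\sin(\theta/2)$. The measure $dz$ is uniform with total mass $Q+1$. The coherent states satisfy

$$\int|z\rangle\langle z|\,dz=1,\qquad|\langle z|z'\rangle|\le e^{-|z-z'|^2/2}.$$

For a function $f$ and a one-body operator $S$ we write

$$T_f=\int f(z)|z\rangle\langle z|\,dz,\qquad X_f=\sum_i(T_f)_i,\qquad\Gamma(S)=S^{\otimes N}.$$

Thus $\langle X_f\rangle=\nu\int f$.

Let $G_x(z)=|z-x|^2$ and $s_x=G_x/Q$. The orbitals $|m\rangle$ centered at $x$, with $0\le m\le Q$, have densities $\binom Qm s_x^m(1-s_x)^{Q-m}$. They diagonalize $T_f$ whenever $f$ is radial about $x$.

## III. Excitations

### A. Hole and particle operators

For a point $x$ with unit spinor $(x_1,x_2)$, the quasihole and quasiparticle operators [1, 18] are

$$O^+_x=\prod_i(x_2\zeta_{1i}-x_1\zeta_{2i}),\qquad O^-_x=\prod_i\Big(\bar x_2\frac{\partial}{\partial\zeta_{1i}}-\bar x_1\frac{\partial}{\partial\zeta_{2i}}\Big).$$

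They are the spherical versions of the operators used in Ref. [3], and $O^\sigma_x$ changes the flux by $\sigma=\pm1$. For $\sigma=-1$ we assume $\nu_*<1$.

Up to position-independent factors, the squared norms of $O^\sigma_x\psi$ and $O^\sigma_xO^\sigma_y\psi$ are

$$Z_1=\langle\Gamma(S_x)\rangle,\qquad Z_2=\langle\Gamma(S_{xy})\rangle .$$

For holes, $S_x=T_{G_x}$ and $S_{xy}=T_{G_xG_y}$. For particles, applying the derivatives to a coherent state shows that $S_x$ and $S_{xy}$ are determined by $\langle z|S_x|z\rangle=G_x(z)$ and $\langle z|S_{xy}|z\rangle=G_x(z)G_y(z)$.

We put both cases in the form $S_x=T_{g_x}$, $S_{xy}=T_{g_{xy}}$. The map $g\mapsto\langle z|T_g|z\rangle$ multiplies spherical harmonics of degree one by $Q/(Q+2)$, and those of degree two by $Q(Q-1)/[(Q+2)(Q+3)]$. On degrees at most two its inverse is therefore

$$1-\frac{\mathcal L}{Q}+\frac{\mathcal L(\mathcal L+2)}{2Q(Q-1)},$$

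where $\mathcal L$ is the Laplacian of the unit sphere. Since $\mathcal Ls_x=1-2s_x$, we obtain

$$g_x=\begin{cases}G_x,&\sigma=+1,\\(1+2/Q)G_x-1,&\sigma=-1,\end{cases}\qquad g_{xy}=g_xg_y+\frac{\sigma-1}{4}\nabla G_x\!\cdot\!\nabla G_y+O(1). \tag{2}$$

The eigenvalues of $S_x$ are $Q(m+1)/(Q+2)$ for holes and $m$ for particles.

### B. Effective charge and statistical phase

By symmetry $Z_1$ is constant, and $Z_2$ depends only on $d=|x-y|$. Let $s=d^2/Q$. Put $x$ at the pole and move $y$ once around its circle of latitude. Let $\gamma_2$ and $\gamma_1$ be the Berry phases with and without the excitation at $x$.

In the stereographic coordinate $\xi$ of $y$, the states are holomorphic for holes and antiholomorphic for particles. Their squared norms are proportional to $(1+|\xi|^2)^NZ_j$. With $\tau=\log|\xi|^2=\log[s/(1-s)]$, this gives

$$\gamma_j=2\pi\sigma\,(Ns+\partial_\tau\log Z_j),\qquad j=1,2.$$

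In particular $\gamma_1=2\pi\sigma\nu(Q+1)s$, so the effective charge has magnitude $\nu$.

The second excitation changes the total flux by $\sigma$, which adds $2\pi\nu s$ to the Aharonov–Bohm phase. The remainder defines the statistical phase,

$$\gamma_2-\gamma_1=2\pi\nu s-2\varphi_{\rm stat}.$$

In the planar limit $s\to0$ this is the definition of Ref. [2]. The exchange of two opposite vortices, used in Ref. [3], measures the same derivative of $Z_2$. Since $\partial_\tau\log s=1-s$,

$$\varphi_{\rm stat}=\pi\nu-\sigma\pi\,\partial_\tau\log\big(s^{\sigma\nu}Z_2\big). \tag{3}$$

### C. Main result

**Theorem.** *Assume (G), and let $\alpha=1/(24+8\nu)$. There are constants $C$ and $d_0$, independent of $N$ and $Q$, such that for $d_0\le d\le\sqrt{Q/2}$,*

$$\left|\frac{Z_2}{Z_1^2}\,(e\,s)^{\sigma\nu}-1\right|\le Cd^{-\alpha}, \tag{4}$$

*where $e$ is Euler's number. Let $\overline\varphi_{\rm stat}$ be the average of $\varphi_{\rm stat}$, with respect to $\tau$, over any window $D\le d\le(1+\delta)D$ in this range, with $0<\delta\le1$. Then*

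$$|\overline\varphi_{\rm stat}-\pi\nu|\le\frac{C}{\delta D^{\alpha}}. \tag{5}$$

The window has length at least $\delta$ in $\tau$, so (5) follows by integrating (3) and using (4). Its relative width may shrink as $D$ grows. Sections IV and V prove (4).

## IV. Method

The operator $\Gamma(S_x)$ resembles the exponential of a logarithmic potential. The second derivative of that potential decays quickly, so its long-range part costs little energy. We turn this observation into bounds on norms.

### A. Local operators

A *weight* is a positive function with $w(z)\le C\,w(z')(1+|z-z'|)^{C}$, where this $C$ is purely numerical. For a one- or two-body operator, $B=\mathcal O(w)$ means that its coherent-state matrix elements are bounded by $Cw(z)e^{-c\,\mathrm{diam}}$. Here $z$ is any of the points involved, and diam is their diameter. Such bounds multiply under operator products, and $|f|\le w$ implies $T_f=\mathcal O(w)$. We call the matrix elements $\langle z|B|z'\rangle$, at fixed $z$, the *row* $z$ of $B$.

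For Hermitian one-body $B$, inserting two resolutions of the identity and using Cauchy–Schwarz gives

$$B=\mathcal O(w)\quad\Longrightarrow\quad\pm B\le CT_w. \tag{6}$$

For a normalized many-body state $\Phi$, define

$$n_z=\sum_i|z\rangle\langle z|_i,\qquad m_\Phi(z)=\|n_z\Phi\|^2 .$$

The pair density of $\Phi$ is the expectation of $n_zn_{z'}-\langle z|z'\rangle\sum_i|z\rangle\langle z'|_i$, which is at most $1+m_\Phi(z)+m_\Phi(z')$. The same argument therefore gives, for two-body $B=\mathcal O(w)$,

$$\Big|\langle\Phi|\sum_{i<j}B_{ij}|\Phi\rangle\Big|\le C\int w\,(1+m_\Phi). \tag{7}$$

By Schur's lemma,

$$P_l=\frac{2Q-2l+1}{Q+1}\int|\phi_{l,z}\rangle\langle\phi_{l,z}|\,dz, \tag{8}$$

where $\phi_{l,z}$ is the normalized highest-weight pair state at $z$, and $\phi_{0,z}=|z\rangle|z\rangle$. Each $\phi_{l,z}$ is a combination of the products $|m\rangle|l-m\rangle$ of orbitals centered at $z$. Hence the matrix elements of $V$ are bounded by $Ce^{-c\,\mathrm{diam}^2}$.

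**Lemma 1.** *There is a numerical $\varepsilon_0>0$ with the following property. Let $f_1,f_2,f_3$ be real, with $|\nabla f_i|\le v\le\varepsilon_0$ for a weight $v$. Fix $z$ and put $A_i=T_{f_i}-f_i(z)$. For $0\le p\le3$, let $R_p$ be the sum of the terms of degree at least $p$ in the expansion of $e^{A_1}e^{A_2}e^{A_3}$. Then*

$$|\langle z|R_p|z'\rangle|\le Cv(z)^pe^{-|z-z'|}.$$

*Proof.* A word of degree $j$ is an integral over chains $z,z_1,\dots,z_j,z'$. The integrand contains the overlaps of consecutive points and $j$ factors $f_i(z_a)-f_i(z)$. Let $\Lambda$ be the length of the chain. Each such factor is bounded both by $2\varepsilon_0\Lambda$ and by $Cv(z)e^{\Lambda}$. Use the second bound for $p$ factors and the first for the others.

The coefficients of the words of degree $j$ sum to $3^j/j!$. Moreover $\Lambda^{j-p}/j!\le e^\Lambda$ and $1\le e^{\Lambda-|z-z'|}$. The resulting factor $e^{(p+2)\Lambda}$ is absorbed, link by link, by the Gaussian overlaps. Thus degree $j$ contributes at most $Cv(z)^pe^{-|z-z'|}(C\varepsilon_0)^{j-p}$, which is summable for small $\varepsilon_0$. ∎

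In particular, $e^{T_f}=\mathcal O(e^f)$ whenever $e^f$ is a weight and $|\nabla f|\le\varepsilon_0$.

### B. Local occupation numbers

**Lemma 2.** *Enlarge the orbital space to $\mathfrak h\oplus\mathfrak h'$, extend $V$ by zero, and let $N'$ count the particles in $\mathfrak h'$. There is a constant $\mu$ such that $H'=H+\mu N'$ satisfies (G), with the same $E$, $\psi$ and $\Delta$.*

*Proof.* Let $E(p)$ be the $p$-particle ground energy, with ground state $\Phi$, and let $\mathcal D=\kappa(Q+1)$. Use the trial states $a_b^\dagger\Phi$, where $b$ runs over a one-particle basis. Their squared norms sum to $\mathcal D\pm p$, with the upper sign for bosons.

Normal ordering shows that $\sum_ba_b[H,a_b^\dagger]$ equals $\pm2H$ plus a one-body term. That term is a partial trace of $V$, and has bounded one-particle norm by (8). Hence

$$E(p+1)\le E(p)+\frac{\pm2E(p)+Cp}{\mathcal D\pm p}.$$

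For fermions the increment is bounded for $p<N$, since $\nu_*<\kappa$. For bosons, iteration first gives $E(p)\le C\mathcal D$, and then again a bounded increment. So $E(N-j)\ge E-C_1j$, and we take $\mu=C_1+\Delta$. ∎

Write $\mathcal E(\Phi)=\langle\Phi|H|\Phi\rangle-E$ for the excitation energy.

**Lemma 3.** *For every normalized $N$-particle LLL state $\Phi$ and every weight $w$,*

$$\int w\,m_\Phi\le C\,[1+\mathcal E(\Phi)]\int w .$$

*Proof.* For fermions $m_\Phi\le\kappa^2$. For bosons, first take $w=(1+G_x/\lambda^2)^{-2}$ with $\lambda$ large, so that $|\nabla w|\le2w/\lambda$.

Let $K=e^{-T_w}$. Apply the isometry $K\oplus(1-K^2)^{1/2}$, from $\mathfrak h$ to $\mathfrak h\oplus\mathfrak h$, to every particle. The resulting state has $H'$-energy at least $E$. Since $1-K^2\le2T_w$, this says

$$\langle\Phi|\sum_{i<j}\big(V-K^{\otimes2}VK^{\otimes2}\big)_{ij}|\Phi\rangle\le\mathcal E(\Phi)+2\mu\int w\,\langle\Phi|n_z|\Phi\rangle .$$

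By Lemma 1 with $p=1$, the operator $K^{\otimes2}$ multiplies $\phi_{l,z}$ by $e^{-2w(z)}$, up to a localized error of size $w(z)/\lambda$. Use (8) and $1-e^{-4w}\ge w/2$, and discard the positive terms with $l>0$:

$$V-K^{\otimes2}VK^{\otimes2}\ge\frac{V_0}{2}\int w\,|zz\rangle\langle zz|\,dz+\mathcal O(w/\lambda).$$

Now $\sum_{i\ne j}|zz\rangle\langle zz|_{ij}=n_z^2-n_z$ and $\langle\Phi|n_z|\Phi\rangle\le m_\Phi^{1/2}$. With (7) we obtain

$$\frac{V_0}{4}\int w\,m_\Phi\le\mathcal E(\Phi)+C\int w\,m_\Phi^{1/2}+\frac C\lambda\int w\,(1+m_\Phi).$$

Fix $\lambda$ large and absorb the terms containing $m_\Phi$ into the left side. This bounds the integral of $m_\Phi$ over any unit disk by $C[1+\mathcal E(\Phi)]$. A general weight is comparable to a constant on each unit disk, which proves the claim. ∎

### C. Slow deformations of the ground state

Let $v\ge Q^{-1/2}$ be a weight. We call a real function $f$ *$v$-slow* if $|\nabla f|\le v$, $|\nabla^2f|\le v^2$, and $e^f$ is a weight. Here $\nabla^j$ is the $j$th covariant derivative.

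At any point $z$, the function $\ell(z')=f(z)+\nabla f(z)\cdot(z'-z)$ is affine in $\mathbb R^3$ and satisfies

$$|f(z')-\ell(z')|\le Cv(z)^2(1+|z-z'|)^C. \tag{9}$$

The curvature of the sphere is covered by the condition $v\ge Q^{-1/2}$.

**Lemma 4.** *There is $\varepsilon>0$ such that the following holds for $v$-slow functions with $v\le\varepsilon$.*

*(i) $\operatorname{Var}_\psi X_f\le C\int v^3$.*

*(ii) If $\int v^3\le\varepsilon$, the normalized state $\Phi\propto e^{X_{f_2}}e^{X_{f_1}}\psi$ has $\mathcal E(\Phi)\le\Delta/2$.*

*Proof.* Consider first two particles. For affine $\ell$, the operator $X_\ell$ is a constant plus a component of the total angular momentum, so it commutes with $V$. To estimate a matrix element of $[X_f,V]$, replace $f$ by $f-\ell$, with $\ell$ taken at one of the points involved. Then (9) gives $[X_f,V]=\mathcal O(v^2)$.

Subtracting only a constant from $f$ shows that $[X_f,\mathcal O(w)]=\mathcal O(vw)$. Therefore

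$$[X_{f'},[X_f,V]]=\mathcal O(v^3) \tag{10}$$

for any two $v$-slow functions. By (G), $\Delta\operatorname{Var}_\psi X_f\le\frac12\langle[X_f,[H,X_f]]\rangle$. Equations (7) and (10), with Lemma 3, prove (i).

For (ii), put $U=e^{X_{f_2}}e^{X_{f_1}}$. Conjugation by $e^{tX_f}$, $|t|\le1$, preserves $\mathcal O(w)$ by Lemma 1. Taylor's formula with integral remainder and (10) give, for two particles,

$$UVU^{-1}=V+[X_{f_1}+X_{f_2},V]+\mathcal O(v^3).$$

The commutator is anti-Hermitian. For $N$ particles, $UHU^{-1}\Phi=E\Phi$. Hence, by (7) and Lemma 3,

$$\mathcal E(\Phi)=\operatorname{Re}\langle\Phi|H-UHU^{-1}|\Phi\rangle\le C[1+\mathcal E(\Phi)]\int v^3 .$$

A small $\varepsilon$ gives the claim. ∎

**Lemma 5.** *Let $f$ be $v$-slow, with $v\le\varepsilon/2$ and $\int v^3\le\varepsilon/8$. If $w\ge0$ and $\int w\le K$, then*

$$\big\langle\Gamma\big(e^{T_f/2}(1+T_w)e^{T_f/2}\big)\big\rangle\le C_K\,e^{\nu\int f}.$$

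*Proof.* Let $X=X_f-\nu\int f$ and $\Phi_t=e^{tX}\psi$, for $0\le t\le1$. Lemma 4(ii) and (G) give $\|\Phi_t\|^2\le2\langle\psi|\Phi_t\rangle^2$. Thus

$$\partial_t\log\langle e^{tX}\rangle=\frac{\langle X\psi|\Phi_t\rangle}{\langle\psi|\Phi_t\rangle}\le\sqrt2\,\|X\psi\|\le C.$$

This proves the case $w=0$.

For general $w$, take $L\ge1$ and define

$$b(z)=C_0\int w(z')\big(1+|z-z'|^2/L^2\big)^{-2}dz'.$$

The smoothing kernel is positive and radial about $z'$. Its Toeplitz operator therefore has $|z'\rangle$ as an eigenvector, with eigenvalue bounded below. For a numerical $C_0$ we get $T_w\le T_b$, and so $1+T_w\le e^{T_b}$.

We have $b\le CK$, $\int b\le CKL^2$, and $|\nabla^jb|\le Cb/L^j$ for $j=1,2$. Put $v_b=C_K\sqrt b/L$. Then $|\nabla b|\le v_b$ and $|\nabla^2b|\le v_b^2$, while $\sup v_b$ and $\int v_b^3$ are at most $C_K/L$. Fix $L=L(K)$ so large that $v+v_b$ meets the conditions of Lemma 4(ii), and that $|b(z)-b(z')|\le\log(1+|z-z'|)$. Then $b$ and $f$ are $(v+v_b)$-slow.

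The logarithmic $t$-derivative of $\langle e^{X_f/2}e^{tX_b}e^{X_f/2}\rangle$ is the mean of $X_b$ in the normalized state proportional to $e^{tX_b/2}e^{X_f/2}\psi$. By Lemmas 3 and 4 this mean is at most $C\int b\le C_K$. Integrate over $0\le t\le1$, and use that $\Gamma$ is monotone on positive operators. ∎

### D. Operators with logarithmic profiles

Given one or two centers $x_a$, define

$$u_\rho(z)=\sum_a(\rho+|z-x_a|)^{-1},\qquad\text{so that}\qquad\int u_\rho^3\le C/\rho .$$

Let $u=u_M$. We call a real function $f$ *regular* if $|\nabla^jf|\le C_ju^j$ for $j\ge1$, with numerical $C_j$. Then $e^f$ is a weight, because the integral of $u$ along a geodesic grows at most logarithmically with its length.

We fix $M$ so large that all regular functions used below satisfy the hypotheses of Lemma 5. From now on $Q\ge M^2$, and constants may depend on $M$. For regular $f$ we write

$$S\in[f]\quad\text{if}\quad S=e^{T_f}+\mathcal O(e^fu^3),\qquad\qquad q(f)=f+\tfrac18|\nabla f|^2 .$$

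**Lemma 6.** *Let $f,f'$ be regular.*

*(i) If $f-f'=O(u^3)$, then $[f]=[f']$.*

*(ii) If $S\in[f]$ and $S'\in[f']$, then $S'SS'\in[f+2f']$.*

*(iii) If $g=e^f[1+O(u^3)]$, then $T_g\in[q(f)]$.*

*Proof.* Part (i) follows from Duhamel's formula. Part (ii) follows from Lemma 1, because $e^{A'}e^Ae^{A'}$ and $e^{A+2A'}$ agree through degree two.

For (iii) we use an exact identity for real affine $\ell$:

$$T_{\ell^2}-T_\ell^2=\frac{Q}{4(Q+2)}\,T_{|\nabla\ell|^2}. \tag{11}$$

It suffices to check $\ell=s_x$, for which $|\nabla\ell|^2=4s_x(1-s_x)/Q$. Both sides then have the eigenvalues $(m+1)(Q-m+1)/[(Q+2)^2(Q+3)]$.

Fix a row $z$ and put $A=T_f-f(z)$. Expand $e^f$ to second order in $f-f(z)$. In the quadratic term use (9) and (11). Up to an error of order $e^{f(z)}u(z)^3$, the row $z$ of $T_g$ is that of

$$e^{f(z)}\Big(1+A+\tfrac12A^2+\tfrac18|\nabla f(z)|^2\Big).$$

Lemma 1 gives the same expression for $e^{T_{q(f)}}$, since $\nabla(q(f)-f)=O(u^3)$. ∎

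Define the normalized expectation

$$W_f(S)=e^{-\nu\int f}\,\langle\Gamma(S)\rangle .$$

**Lemma 7.** *Let $f$ be regular, and let $S=e^{T_f}+\mathcal O(e^fw_0)$ be Hermitian, with $\int w_0\le C$. Then $|W_f(S)|\le C$. If $S'$ is Hermitian and $S'-S=\mathcal O(e^fw)$ with $\int w=\beta\le1$, then*

$$|W_f(S')-W_f(S)|\le C\beta .$$

*Proof.* By (6), $\pm S\le P$ and $\pm(S'-S)\le B$, where

$$P=e^{T_f/2}(1+CT_{w_0})e^{T_f/2},\qquad B=Ce^{T_f/2}T_we^{T_f/2}.$$

Inequalities $\pm S_i\le P_i$ imply $\pm\bigotimes_iS_i\le\bigotimes_iP_i$. For two factors this follows from

$$2(P_1\otimes P_2\pm S_1\otimes S_2)=(P_1+S_1)\otimes(P_2\pm S_2)+(P_1-S_1)\otimes(P_2\mp S_2),$$

and the general case follows by induction. Hence $|\langle\Gamma(S)\rangle|\le\langle\Gamma(P)\rangle$. Expanding the tensor powers also gives

$$|\langle\Gamma(S')-\Gamma(S)\rangle|\le\langle\Gamma(P+B)-\Gamma(P)\rangle\le\beta\,\langle\Gamma(P+B/\beta)\rangle .$$

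The last step holds because $\langle\Gamma(P+tB)\rangle$ is a polynomial in $t$ with nonnegative coefficients. Lemma 5 bounds both right-hand sides. ∎

## V. The norm of two excitations

We split each excitation into a core of radius

$$r=d^{1/(12+4\nu)}$$

and a slowly varying tail. We take $d_0$ large enough that $r\gg M$. Note that $d\ge r^3$.

### A. Cores and tails

Choose a smooth nondecreasing function $\vartheta$ on $\mathbb R$ that is constant for $t\le1$, equals $\log t$ for $t\ge4$, and satisfies $\vartheta(t)\ge\log t$ for $t>0$. Define

$$\phi_{x,\rho}=\log\rho^2+\vartheta(g_x/\rho^2),\qquad\phi_x=\phi_{x,M}.$$

The function $\phi_{x,\rho}$ is constant for $|z-x|\le\rho/2$ and equals $\log g_x$ for $|z-x|\ge3\rho$. Its derivatives obey $|\nabla^j\phi_{x,\rho}|\le C_j(\rho+|z-x|)^{-j}$.

Let $\chi=\frac14\nabla\phi_x\cdot\nabla\phi_y$. Equation (2) gives

$$g_x=e^{\phi_x}[1+O(u^3)],\qquad g_{xy}=e^{\phi_x+\phi_y+(\sigma-1)\chi}[1+O(u^3)].$$

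Since $q(\phi_x+\phi_y)=q(\phi_x)+q(\phi_y)+\chi$, Lemma 6 yields

$$S_x\in[f_x],\quad f_x=q(\phi_x);\qquad S_{xy}\in[f],\quad f=f_x+f_y+\sigma\chi .$$

Put $W_1=W_{f_x}(S_x)$ and $W_2=W_f(S_{xy})$. Both are bounded by Lemma 7, and

$$\frac{Z_2}{Z_1^2}=\frac{W_2}{W_1^2}\,e^{\sigma\nu\int\chi}. \tag{12}$$

The gradient of $\phi_x-\log G_x$ is at most $C|z-x|^{-1}(1+|z-x|)^{-2}$. Replacing $\phi_x,\phi_y$ by $\log G_x,\log G_y$ therefore changes $\int\chi$ by $O(1/d)$. On the unit sphere, $\mathcal L\log s_x=4\pi\delta_x-1$, and $\log s_x$ has mean $-1$. Integration by parts gives

$$\int\chi=-(1+1/Q)(1+\log s)+O(1/d)=-\log(es)+O(1/d). \tag{13}$$

It remains to show that $W_2/W_1^2=1+O(d^{-\alpha})$.

The cores are described by

$$c_x=g_xe^{-\phi_{x,r}},\qquad\eta_x=\phi_x-\phi_{x,r},\qquad k_x=q(\eta_x).$$

We have $|c_x|\le1$. Outside the disk $|z-x|\le3r$, we have $c_x=1$ and $k_x=0$. With $k=k_x+k_y$, Lemma 6 gives $T_{c_x}\in[k_x]$ and $T_{c_xc_y}\in[k]$.

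The tails are

$$h_x=f_x-k_x=\phi_{x,r}+\tfrac18\nabla\phi_{x,r}\cdot(2\nabla\phi_x-\nabla\phi_{x,r}),\qquad h=f-k=h_x+h_y+\sigma\chi .$$

The function $h_x$ is constant for $|z-x|\le r/2$. Also $|\nabla^j\chi|\le Cu^{j+1}/d$ for $j\le2$. Since $u\le ru_r$ and $d\ge r^3$, both $h_x$ and $h$ are $Cu_r$-slow.

### B. Removing the tails

Consider

$$S(t)=e^{tT_h/2}\,T_{c_xc_y}\,e^{tT_h/2},\qquad0\le t\le1 .$$

By Lemma 6, $S(t)\in[k+th]$ and $S(t)^2\in[2k+2th]$. Differentiation gives

$$\partial_tW_{k+th}(S(t))=e^{-\nu\int(k+th)}\operatorname{Re}\Big\langle\Big(X_h-\nu\!\int\!h\Big)\psi\,\Big|\,\Gamma(S(t))\psi\Big\rangle .$$

Cauchy–Schwarz, Lemma 4(i) and Lemma 7 bound this by

$$(\operatorname{Var}_\psi X_h)^{1/2}\;W_{2k+2th}\big(S(t)^2\big)^{1/2}\le Cr^{-1/2}. \tag{14}$$

Next we show that

$$S_{xy}-S(1)=\mathcal O(e^fu_r^3). \tag{15}$$

Both operators belong to $[f]$. This proves (15) for rows farther than $r/4$ from both centers, where $u\le Cu_r$.

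Now take a row with $|z-x|\le r/4$. On the larger disk of radius $r/2$ about $x$, we have $c_y=1$, $h_y=\log g_y+O(d^{-2})$ and $\chi=O(1/d)$. Together with (2), this gives on that disk

$$|\nabla h|\le C/d,\qquad|g_{xy}-c_xc_ye^h|\le Ce^f/d. \tag{16}$$

Let $a(z')$ be the distance from $z'$ to the complement of the two disks of radius $r/2$. The weight $v=C/d+Cr^{-1}(1+a)^{-2}$ bounds $|\nabla h|$ everywhere, and $v(z)\le Cr^{-3}$. By Lemma 1 with $p=1$, the row $z$ of $S(1)$ equals that of $T_{c_xc_ye^h}$ up to $Ce^{f(z)}r^{-3}$. By (16), so does the row of $S_{xy}$, because the exterior of the disk contributes only exponentially small terms. The same holds near $y$, which proves (15).

Equations (14) and (15) and Lemma 7 remove the tails. The same argument applies with $y$ absent. Thus

$$W_2=W_k(T_{c_xc_y})+O(r^{-1/2}),\qquad W_1=W_{k_x}(T_{c_x})+O(r^{-1/2}). \tag{17}$$

### C. Decoupling the cores

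We now let $\mathfrak h'$ in Lemma 2 be the sum of all higher Landau levels. Then $H'$ acts on arbitrary wave functions, and we may use the commuting multiplication operators

$$F_y=e^{-\nu\int k_y}\prod_ic_y(z_i).$$

Since $\psi$ lies in the LLL, $\langle F_y\rangle=W_{k_y}(T_{c_y})$ and $\langle F_xF_y\rangle=W_k(T_{c_xc_y})$.

We first need bounds that are polynomial in $r$. By Lemma 6, $T_{c_y^2}\in[k']$, where

$$k'=q(2\eta_y)=2k_y+\tfrac14|\nabla\eta_y|^2,\qquad\tfrac14\int|\nabla\eta_y|^2\le2\log r+C .$$

Lemma 7 therefore gives

$$\|F_y\psi\|^2\le Cr^{2\nu}. \tag{18}$$

Since $e^{k'}\ge cr^{-4}$, that lemma also applies, uniformly in $z_1,z_2$, to

$$T_{c_y^2}+r^{-4}\big(|z_1\rangle\langle z_1|+|z_2\rangle\langle z_2|\big).$$

Expand the tensor power of this operator into positive terms, and keep the terms with one or two projectors. These are the one- and two-particle densities of $\psi$, with the factor $e^{-2\nu\int k_y}\prod c_y^2$ inserted for the remaining particles. It follows that these *weighted densities* are at most $Cr^{8+2\nu}$.

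Consider the quadratic form

$$\mathcal K(y,y')=\operatorname{Re}\langle F_y\psi|(H'-E)F_{y'}\psi\rangle=\tfrac12\big\langle[F_y,[H',F_{y'}]]\big\rangle .$$

In position space, the double commutator multiplies the kernel of $H'$ between configurations $\mathbf z$ and $\mathbf z'$ by

$$-[F_y(\mathbf z)-F_y(\mathbf z')]\,[F_{y'}(\mathbf z)-F_{y'}(\mathbf z')].$$

The terms of $H'$ that contribute are the pair interactions and the one-particle LLL projectors in $N'$. Each changes at most two coordinates and has a kernel bounded by $Ce^{-c\,\mathrm{diam}^2}$. The first bracket vanishes unless an old or new value of one of these coordinates lies within $3r$ of $y$. The same holds for the second bracket and $y'$.

For $y=y'$, apply Cauchy–Schwarz to the unchanged coordinates. This produces the weighted densities, integrated over an area $O(r^2)$. Since $H'-E\ge0$, we get for all $y,y'$

$$|\mathcal K(y,y')|\le\mathcal K(y,y)\le Cr^{10+2\nu}. \tag{19}$$

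For distant $y,y'$, use instead $|c_y|\le1$, $\int|k_y|\le Cr^2$, and Lemma 3 for $\psi$. The kernel must now connect the two disks. Hence, for a sufficiently large constant $C_2$ and $|y-y'|\ge C_2r$,

$$|\mathcal K(y,y')|\le Cr^2e^{Cr^2-c(|y-y'|-6r)^2}\le Ce^{-|y-y'|}. \tag{20}$$

Let $\overline F$ be the average of $F_y$ over the circle $|y-x|=d$. Its radius is at least $d/\sqrt2$, because $s\le1/2$. Lemma 2, with (19) and (20), gives

$$\operatorname{Var}_\psi\overline F\le\Delta^{-1}\,\overline{\mathcal K(y,y')}\le Cr^{11+2\nu}/d,$$

where the bar on the right averages both points over the circle.

Rotation invariance about $x$ implies $\langle F_xF_y\rangle=\langle F_x\overline F\rangle$. By (18),

$$|\langle F_xF_y\rangle-\langle F_x\rangle\langle F_y\rangle|\le Cr^{11/2+2\nu}d^{-1/2}=Cr^{-1/2}.$$

Combining this with (17), we find

$$W_2=W_1^2+O(r^{-1/2}). \tag{21}$$

### D. A lower bound for one excitation

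The operators $S_x$ and $T_{f_x}$ are diagonal in the orbitals centered at $x$. Write their eigenvalues as $e^{t_m}(1+B_m)$ and $t_m$, respectively. Since $S_x\in[f_x]$, Eq. (6) gives $\sum_m|B_m|\le C\int u^3\le C$.

We have $f_x\le\log(1+G_x)+C$, so Jensen's inequality gives $t_m\le\log(m+2)+C$. Comparison with the eigenvalues stated after (2) shows that $1+B_m\ge c$. The only exception is $m=0$ for particles, where $1+B_0=0$.

Let $N_m$ be the orbital occupations, and define

$$Y=X_{f_x}-\nu\!\int\!f_x+{\sum_m}'N_m\log(1+B_m),$$

where the prime omits the exceptional term. All these operators commute. Lemma 4(i) and $\langle N_m\rangle=\nu$ give $\langle|Y|\rangle\le C$.

For holes, $W_1=\langle e^Y\rangle\ge e^{-C}$. For particles, $W_1=\langle e^Y\mathbf 1_{N_0=0}\rangle$, and the event $N_0=0$ has probability at least $1-\nu_*$. Jensen's inequality, conditioned on this event, gives

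$$W_1\ge(1-\nu_*)\,e^{-C/(1-\nu_*)}.$$

In both cases $W_1\ge c$. Equations (12), (13) and (21), with $r^{-1/2}=d^{-\alpha}$, prove (4). This completes the proof of the Theorem. ∎

## VI. Perturbed Laughlin states and other ground states

### A. Unconditional results

Take spinless fermions with $H=\sum_{i<j}(P_1)_{ij}$ and $Q=3(N-1)$. For all sufficiently large $N$, the Laughlin state is the unique ground state, and (G) holds with $\Delta=1/25$ [12]. The constant has been improved to $1/5$ [13, Corollary 1.2], and another proof of a uniform gap is given in Ref. [14].

Particle–hole conjugation maps $H$ to itself plus a constant and a one-body term. The one-body term is rotation invariant, so it is a multiple of the particle number. Hence (G) holds with the same gap at the same flux and $N=2Q/3$. The ground state there is the conjugate of the Laughlin state, and it is not a zero mode of $H$.

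**Corollary.** *For all sufficiently large systems, (4) and (5) hold without further hypotheses, for both $O^+$ and $O^-$, in the $1/3$ Laughlin state and in its $2/3$ conjugate. At fixed $\delta$, as $D\to\infty$ with $(1+\delta)D\le\sqrt{Q/2}$, the averaged statistical phases tend to $\pi/3$ and $2\pi/3$, respectively.*

In particular, Laughlin's quasielectrons have the anyonic statistical phase, in the averaged sense of (5). It has the same sign as for quasiholes. This answers the question of Refs. [8, 9] on the sphere.

There is no conflict with the numerical results of Refs. [8, 10], which concern finite droplets with an edge. We make no statement about the quasielectron spin studied in Ref. [10].

### B. Perturbing the bosonic 1/2-Laughlin state

Take bosons with $V=V_0P_0+V_2P_2$ and $Q=2(N-1)$. This is the spherical version of the model of Ref. [3]. At every ratio $V_2/V_0\ge0$ for which (G) holds uniformly in $N$, the effective charge tends to $1/2$ and the averaged statistical phase tends to $\pi/2$. No smallness of $V_2/V_0$ is needed, and no overlap with the Laughlin state is assumed. The robustness seen for six particles thus extends to arbitrarily large systems, at large separations, throughout the gapped region.

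Conversely, suppose that $|\overline\varphi_{\rm stat}-\pi\nu|$ stays bounded away from zero along a sequence of such systems, with $D\to\infty$ and $\delta$ fixed. Then the gap must tend to zero along that sequence. A persistent departure from the Laughlin angle is therefore a rigorous signal that the gap closes.

The Theorem applies equally to any gapped ground state of (1) in a composite-fermion phase, and to two-component bosons in the $(221)$ phase. In each case the vortex acting on all particles has the averaged phase $\pi\nu$.

## VII. Summary and discussion

We have shown that a gap and rotation invariance fix the large-distance norm of two Laughlin quasiholes or quasiparticles, including its prefactor. The averaged statistical phase is then $\pi\nu$. This extends the few-particle evidence of Ref. [3] to all gapped ground states of the Hamiltonians (1), with an error bound that is uniform in the system size.

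The same universality limits what vortex braiding can reveal. The limiting phase depends only on $\nu$, so it cannot distinguish two gapped phases at the same filling. The vortices also need not be the elementary excitations of the phase.

Several questions remain open. We have not proved the gap for bosons with $V_2>0$, so Sec. VI B is conditional on (G). Equation (5) controls averages over windows, and not the phase at each single separation. Finally, the exponent $\alpha$ is not optimized and the constants are not evaluated, so the bound does not give numerical error bars for six particles.

## References

[1] R. B. Laughlin, Phys. Rev. Lett. **50**, 1395 (1983).

[2] D. Arovas, J. R. Schrieffer and F. Wilczek, Phys. Rev. Lett. **53**, 722 (1984).

[3] T. Graß, B. Juliá-Díaz and M. Lewenstein, *Topological phases in small quantum Hall samples*, arXiv:1310.1817.

[4] G. Lambert, D. Lundholm and N. Rougerie, *Quantum statistics transmutation via magnetic flux attachment*, arXiv:2201.03518.

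[5] A. Kapustin and N. Sopenko, J. Math. Phys. **61**, 101901 (2020).

[6] S. Bachmann, M. Corbelli, M. Fraas and Y. Ogata, *Tensor category describing anyons in the quantum Hall effect and quantization of conductance*, arXiv:2410.04736.

[7] S. Bachmann, S. Schraven, J. Shapiro and S. Warzel, *Fractional Hall conductance of Laughlin states from a topological index*, arXiv:2608.27767.

[8] H. Kjønsberg and J. Myrheim, *Numerical study of charge and statistics of Laughlin quasi-particles*, arXiv:cond-mat/9805101.

[9] T. H. Hansson, M. Hermanns and S. Viefers, *Quantum Hall quasielectron operators in conformal field theory*, arXiv:0903.0937.

[10] A. Nardin and L. Mazza, *Laughlin's quasielectron as a non-local composite fermion*, arXiv:2306.13972.

[11] M. Gattu and J. K. Jain, *Shape deformation and braid statistics of fractional quantum Hall quasiparticles*, arXiv:2609.20985.

[12] OpenAI, *A Fock-space inequality and the Laughlin spectral gap*, preprint (September 2026), github.com/openai/math.

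[13] Q. Gao, *Improving the lower bound on the Laughlin gap: An SDP search*, arXiv:2610.12700.

[14] M. G. Scheer and E. Khalaf, *A hierarchy of exact lower bounds on the Laughlin spectral gap*, arXiv:2610.18854.

[15] S. M. Girvin, A. H. MacDonald and P. M. Platzman, Phys. Rev. B **33**, 2481 (1986).

[16] M. Gromov and V. D. Milman, Amer. J. Math. **105**, 843 (1983); S. Aida and D. Stroock, Math. Res. Lett. **1**, 75 (1994).

[17] F. A. Berezin, Commun. Math. Phys. **40**, 153 (1975).

[18] F. D. M. Haldane, Phys. Rev. Lett. **51**, 605 (1983).
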